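\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\scal}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Uniform in time mean-field limit for a dispersing cloud of self-gravitating fermions}
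\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ fermions in $\RR^3$ with Newtonian attraction, in the mean-field scaling and without cutoff. We show that any solution of the Vlasov--Poisson system which decays at the free rate describes their velocities and rescaled positions up to an error $N^{-c}$, uniformly for all times. In particular, the cloud never collapses. The full phase space distribution is described up to times $\exp(N^c)$. The proof combines a Wasserstein estimate with a convex propagation observable built from optimal transport.
\end{abstract}

\section{Introduction}

\subsection{Statement of the results}

Let $N\ge2$, $\hbar=N^{-1/3}$ and $\lambda>0$. We study $N$ fermions in $\RR^3$ moving under their own gravity,
\begin{equation}\label{eq:schr}
i\hbar\partial_t\Psi=H\Psi,\qquad H=\frac12\sum_{j}|p_j|^2-\frac\lambda N\sum_{j<k}\frac1{|x_j-x_k|},\qquad p_j=-i\hbar\nabla_{x_j}.
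\end{equation}
The state is a normalised antisymmetric wave function, or a mixture of such functions. The expected limit as $N\to\infty$ is the gravitational Vlasov--Poisson system
\begin{equation}\label{eq:vp}
\partial_tf+v\cdot\nabla_xf+\lambda(K*\rho)\cdot\nabla_vf=0,\qquad \rho=\int f\,\dd v,\qquad K=\nabla\frac1{|x|}.
\end{equation}
Let $f_0\in C^1_c(\RR^6)$ be a probability density. Then \eqref{eq:vp} has a unique global classical solution (\cite{Pfa,LPe}), which conserves the energy
\[
\cE=\frac12\iint|v|^2f\,\dd x\,\dd v-\frac\lambda2\iint\frac{\rho(x)\rho(x')}{|x-x'|}\,\dd x\,\dd x' .
\]
We call the solution \emph{dispersive} if it decays at the rate of free transport, that is,
\begin{equation}\label{eq:disp}
\|\rho_t\|_{L^\infty}+\|\nabla(K*\rho_t)\|_{L^\infty}\lesssim(1+t)^{-3},\qquad t\ge0.
\end{equation}
This holds for any $f_0$ once $\lambda$ is small, but the theorems below assume no smallness.

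An expanding cloud is best described in the coordinates
\begin{equation}\label{eq:coord}
s=1+t,\qquad y=x/s,\qquad w=sv-x .
\end{equation}
We use $s\ge1$ as the time variable, and write $\scal{\cdot}_s$ for the quantum expectation at time $t=s-1$. Let $g_s$ and $\bar f_s$ be the laws of $(y,w)$ and of $(y,v)$ under $f_t$. The wave function in the coordinates \eqref{eq:coord} is
\[
\Phi(s,Q)=s^{3N/2}e^{-is\sum_j|q_j|^2/2\hbar}\,\Psi(s-1,sQ),\qquad Q=(q_1,\dots,q_N).
\]
Fix a real radial $G_0\in C_c^\infty(\{|x|<1\})$ with $\|G_0\|_{L^2}=1$, and set $b=\hbar^{2/3}$, $G=b^{-3/2}G_0(\cdot/b)$. For $Z=(z_1,\dots,z_N)$ with $z_j=(y_j,w_j)$, put
\begin{equation}\label{eq:husimi}
u(s,Z)=(2\pi\hbar)^{-3N/2}\int\prod_{j}\Big(G(q_j-y_j)e^{-iw_j\cdot q_j/\hbar}\Big)\Phi(s,Q)\,\dd Q .
\end{equation}
The Husimi function $m=|u|^2$ is a probability density on $\RR^{6N}$, and we denote its law and expectation by $\PP_s$ and $\EE_s$. The variables $y_j$ and $w_j$ are a joint measurement of $x_j/s$ and $sp_j-x_j$, with errors of size $b=N^{-2/9}$ and $\hbar/b=N^{-1/9}$. The measured velocity is $v_j=y_j+w_j/s$. We compare the empirical measure $\mu_Z=\frac1N\sum_j\delta_{z_j}$ with $g_s$ in the distance
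\[
d(\mu,\nu)=\inf_\pi\int\min\{|z-z'|,1\}\,\dd\pi,
\]
where $\pi$ runs over the couplings of $\mu$ and $\nu$. On the initial state we assume that, for some $a\in(0,\frac1{10}]$ and $C_0>0$,
\begin{equation}\label{eq:data}
\EE_1\,d(\mu_Z,g_1)\le C_0N^{-a},\qquad \frac1N\scal{H}_1\le\cE+C_0N^{-a},\qquad \frac1N\sum_j\scal{|x_j|^2}_1\le C_0 .
\end{equation}
Such states exist whenever $f_0$ obeys the Pauli bound $f_0\le(2\pi)^{-3}$. Our main result is the following.

\begin{thm}\label{th:main}
Suppose that $f$ is dispersive and that \eqref{eq:data} holds. Then
\[
\sup_{s\ge1}\ \EE_s\,d\Big(\frac1N\sum_j\delta_{(y_j,v_j)},\,\bar f_s\Big)\lesssim N^{-a/32},
\]
with a constant independent of $N$.
\end{thm}

It is obtained from two finer statements with overlapping time ranges. The first one keeps track of the variable $w$. It therefore also captures the logarithmic correction to free motion caused by the long range of the force.

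\begin{thm}\label{th:exp}
Under the assumptions of Theorem~\ref{th:main}, we have
\[
\EE_s\,d(\mu_Z,g_s)\lesssim N^{-a/8}\qquad\text{whenever}\quad 1+\log s\le N^{a/40}.
\]
\end{thm}

The second one concerns all later times. Let $\sigma$ be the limit as $t\to\infty$ of the velocity marginal of $f_t$, and let $W_2$ be the quadratic Wasserstein distance.

\begin{thm}\label{th:late}
Under the assumptions of Theorem~\ref{th:main}, for $N$ large and all $s\ge\exp(3N^{a/50})$, we have
\[
\Big\langle W_2^2\Big(\frac1N\sum_j\delta_{x_j/s},\sigma\Big)+\frac1N\sum_j\Big|p_j-\frac{x_j}s\Big|^2+\frac1{N^2}\sum_{j<k}\frac1{|x_j-x_k|}\Big\rangle_s\lesssim N^{-a/16}.
\]
\end{thm}

\begin{rem}
The ground state energy of $H$ is negative and of order $N$ (\cite{LL}). Conservation of energy thus allows a positive fraction of the cloud to collapse, with the released energy carried away by the rest. The last term in Theorem~\ref{th:late} shows that this does not happen, however long one waits at fixed $N$.
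\end{rem}

\begin{rem}
We have not optimised the exponents. We do not expect Theorem~\ref{th:exp} to hold for all times: heuristically, the nearest neighbours of a particle shift its $w$ coordinate by $N^{-1/3}\log s$. We do not prove this.
\end{rem}

\subsection{Background and motivation}

The derivation of the Vlasov equation from quantum mechanics goes back to Narnhofer--Sewell \cite{NS} and Spohn \cite{Spo}, for smooth potentials. Quantitative results in the scaling \eqref{eq:schr} were obtained in \cite{EESY,BPS,BPSS}, mostly by way of the Hartree--Fock equation. A direct approach through Husimi functions was developed by Chen--Lee--Liew \cite{CLL1}; see \cite{CS} for a recent extension.

The physical potential $\pm|x|^{-1}$ is harder. The passage from Hartree to Vlasov--Poisson is understood (\cite{LPa,LS}). For the many-body step, the result of \cite{PRSS} is conditional on commutator bounds for the Hartree--Fock solution, and that of \cite{CLL2} uses a regularised potential. Chong--Lafleche--Saffirio \cite{CLS} treat $|x|^{-\alpha}$ with $\alpha<\frac12$ locally in time, and reach $\alpha=1$ with an $N$-dependent cutoff or on a small time scale. For classical particles, He--Lin \cite{HL} recently treated the repulsive potential without cutoff on a short time interval.

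All these results are either restricted to bounded times, or have constants growing at least exponentially in $t$. They therefore say nothing after a time of order $\log N$. On the other hand, the long time behaviour of \eqref{eq:vp} near vacuum is known in detail. Small solutions decay (\cite{BD,HRV}) and exhibit modified scattering (\cite{CK,IPWW}), and such solutions also exist for large scattering data (\cite{FOPW,ST}). It is natural to ask whether this theory says anything about the particle system as $t\to\infty$.

Uniform in time results are available for two related limits. One is the semiclassical limit of the Hartree equation (\cite{HH,Smi}). The other is the mean-field limit of weakly interacting bosons at fixed $\hbar$ (\cite{Lee,DL,BDFGL}), where the bound of \cite{Lee} is uniform for short range potentials but grows polynomially in $t$ for $|x|^{-1}$. To our knowledge, Theorem~\ref{th:main} is the first derivation of the gravitational system \eqref{eq:vp} from a many-body dynamics that is uniform in time.

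The sign of the force is an essential difficulty. For a repulsive force there are no bound states, and the pseudo-conformal law (\cite{IR,Per}) gives decay of $v-x/t$ a priori. For gravity this law gives no decay, and one has to rule out the slow growth of bound clusters over an infinite time.

\subsection{Outline of the proof}

The proof of Theorem~\ref{th:exp} uses the Pauli principle twice. It shows that $m$ almost solves the classical Liouville equation with the force smoothed at scale $b$. It also shows that the smoothed density of the particles with bounded $w$ is bounded. This gives access to the following inequality (\cite[Theorem~2.9]{Loe}).

\begin{prop}[Loeper]\label{pr:loeper}
Let $\nu_1,\nu_2$ be non-negative, bounded, compactly supported densities on $\RR^3$ of equal mass. Then
\[
\|K*(\nu_1-\nu_2)\|_{L^2}\le4\pi\max_i\|\nu_i\|_{L^\infty}^{1/2}\,W_2(\nu_1,\nu_2).
\]
\end{prop}

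In the coordinates \eqref{eq:coord}, whose use for \eqref{eq:vp} we take from \cite{FOPW}, the force is of size $1/s$. A plain Gr\"onwall argument would lose at least a power of $s$. We lose only a power of $\log s$, by putting a time dependent weight on the positions in the transport cost, in the spirit of \cite{Iac}.

The error terms of that argument are not integrable in time, so Theorem~\ref{th:late} needs another idea. Since $\sigma$ has a bounded density, giving a common velocity to a fraction $\mathsf m$ of the particles costs an energy $\mathsf m^{5/3}$ per particle of the cloud. By the Pauli principle, their binding releases at most $\mathsf m^{7/3}$. For small $\mathsf m$ the cost wins, so there is an energy barrier against collapse.

To exploit the barrier we need an almost monotone quantity. Following the method of Graf, Yafaev and Derezi\'nski in $N$-body scattering (\cite{Gra,Yaf,Der}), we use the Heisenberg derivative of a convex function that does not depend on the relative position of nearby particles. Their constructions are made for fixed $N$. We need one that is adapted to $\sigma$, and whose constants are polynomial in $N$. We obtain it from an optimal transport problem, to which we add the penalty used in sum-of-norms clustering (\cite{HJBV}). Finally, as the barrier is only local when $\lambda$ is not small, we show that the system does not tunnel through it.

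\subsection*{Organisation of the article}

Section~\ref{sec:main} deduces Theorem~\ref{th:main} from the other two theorems. Section~\ref{sec:prelim} collects three consequences of the Pauli principle. Theorems~\ref{th:exp} and~\ref{th:late} are proved in Sections~\ref{sec:exp} and~\ref{sec:late}. Section~\ref{sec:examples} gives solutions and initial states satisfying our assumptions.

\subsection*{Notation}

Constants may depend on $f$, $\lambda$, $a$, $C_0$ and $G_0$, but not on $N$ or $s$. We take $N$ large, which is no restriction since $d\le1$. We write $L=1+\log s$ and $\eta=G^2$. For $X,X'\in\RR^{3N}$, we set
\[
(X,X')=\frac1N\sum_jx_j\cdot x_j',\qquad\|X\|^2=(X,X),\qquad\mu_X=\frac1N\sum_j\delta_{x_j}.
\]
With $P=(p_1,\dots,p_N)$ and $U=\lambda N^{-2}\sum_{j<k}|x_j-x_k|^{-1}$, we have $\frac2NH=\|P\|^2-2U$. Operators act on antisymmetric functions. The lemmas are written for wave functions and extend to mixtures by averaging. By \eqref{eq:data}, both $\nabla\Psi$ and $|X|\Psi$ lie in $L^2$. This property is preserved by the flow, so $\Phi$ is continuous in $s$ with values in $H^1$.

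\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

We begin with some facts about $f$ that are used throughout. Let $\varrho_s$ be the $y$-marginal of $g_s$, and let $e_s=K*\varrho_s$. The characteristics of \eqref{eq:vp} in the coordinates \eqref{eq:coord} are
\begin{equation}\label{eq:char}
\dot y=s^{-2}w,\qquad\dot w=\lambda s^{-1}e_s(y),
\end{equation}
and \eqref{eq:disp} says that $\varrho_s$ and $\nabla e_s$ are uniformly bounded. The elementary inequality
\begin{equation}\label{eq:interp}
\big\||K|*\nu\big\|_{L^\infty}\lesssim\|\nu\|_{L^\infty}^{2/3}\|\nu\|_{L^1}^{1/3}
\end{equation}
shows that $e_s$ is bounded too. On the support of $g_s$, we therefore have $|w|\lesssim L$, and each characteristic has a limit $y_\infty$ with $|y(s)-y_\infty|\lesssim L/s$. We fix $R\ge1$ such that
\[
\operatorname{supp}g_s\subset\{|y|\le R,\ |w|\le RL\}\qquad\text{for all }s\ge1.
\]
Since $v=y+w/s$, the law of $y_\infty$ is $\sigma$. It is supported in $\{|y|\le R\}$, and it has a bounded density because it is the weak limit of $\varrho_s$. If $\bar\sigma$ is the law of $(y_\infty,y_\infty)$, then
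\begin{equation}\label{eq:limit}
W_2(\varrho_s,\sigma)+W_2(\bar f_s,\bar\sigma)\lesssim L/s .
\end{equation}
The potential energy of $f_t$ is $O(1/s)$, so conservation of energy gives
\begin{equation}\label{eq:M}
M:=\int|y|^2\,\dd\sigma=2\cE .
\end{equation}

We now prove Theorem~\ref{th:main}. The map $(y,w)\mapsto(y,y+w/s)$ is $2$-Lipschitz and sends $g_s$ to $\bar f_s$. Hence the claim for $L\le N^{a/40}$ follows from Theorem~\ref{th:exp}.

For larger $s$, Theorem~\ref{th:late} applies. By Plancherel's theorem, $(y_j)_j$ has the law of $X/s$ under $|\Psi|^2$ plus independent errors of size at most $b$, and
\[
\EE_s|w_j|^2=\scal{|sp_j-x_j|^2}_s+\hbar^2\|\nabla G\|_{L^2}^2 .
\]
It follows that
\[
\EE_s\Big[W_2^2\Big(\frac1N\sum_j\delta_{y_j},\sigma\Big)+\frac1N\sum_j|v_j-y_j|^2\Big]\lesssim N^{-a/16}.
\]
So the expected $W_2$ distance between $\frac1N\sum_j\delta_{(y_j,v_j)}$ and $\bar\sigma$ is $O(N^{-a/32})$. Together with \eqref{eq:limit} and $d\le W_2$, this proves the theorem.

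\section{Preliminary bounds}\label{sec:prelim}

We use the Pauli principle in the following form. If $\Theta\in L^2(\RR^{3n})$ is antisymmetric and $\phi\in L^2(\RR^3)$, then
\begin{equation}\label{eq:pauli}
\Big\|\int\overline{\phi(q_1)}\,\Theta(q_1,\cdot)\,\dd q_1\Big\|_{L^2}^2\le\frac1n\|\phi\|_{L^2}^2\|\Theta\|_{L^2}^2 .
\end{equation}
Let $\Gamma_s=\{|y|\le R+1,\ |w|\le RL+1\}$. The first lemma bounds the density of the particles in $\Gamma_s$; see \cite{FLS,GR} for related arguments.

\begin{lem}\label{le:count}
Let $\Omega_s$ be the set of $Z$ such that
\[
\Big\|\eta*\frac1N\sum_{j:\,z_j\in\Gamma_s}\delta_{y_j}\Big\|_{L^\infty}\le C_1L^3 .
\]
If $C_1$ is large enough, then $\PP_s(\Omega_s^c)\lesssim N^{-2}$ for all $s\ge1$.
\end{lem}

\begin{proof}
Applying \eqref{eq:pauli} $k$ times shows that the $k$-particle marginal of $m$ is at most $(2\pi\hbar)^{-3k}(N-k)!/N!$. The number $n_O$ of points $z_j$ in a set $O\subset\RR^6$ thus satisfies
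\[
\EE_s2^{n_O}=\sum_k\EE_s\binom{n_O}k\le\sum_k\frac{(N|O|)^k}{k!}=e^{N|O|}.
\]
In particular, $\PP_s(n_O\ge3N|O|)\le e^{-N|O|}$. Cover $\Gamma_s$ by $O(b^{-3})$ sets $O$, each the product of a cube of side $b$ with $\{|w|\le RL+1\}$. Their volume is comparable to $b^3L^3$, and $Nb^3=N^{1/3}$. A union bound gives the claim.
\end{proof}

Let $V_b=\eta*\eta*|\cdot|^{-1}$ and $K_b=\nabla V_b$. Then $|V_b|\lesssim b^{-1}$, $|K_b|\lesssim b^{-2}$ and $K_b(0)=0$. By Newton's theorem, $V_b(y)=|y|^{-1}$ for $|y|\ge2b$. The classical dynamics with this potential has the generator
\[
\cL=\partial_s+\sum_j\Big(\frac{w_j}{s^2}\cdot\nabla_{y_j}+\frac\lambda{sN}\sum_kK_b(y_j-y_k)\cdot\nabla_{w_j}\Big).
\]

\begin{lem}\label{le:liouville}
Let $F(s,Z)$ be bounded, Lipschitz on bounded time intervals, and symmetric in the $z_j$. Suppose that, for some $\Lambda>0$,
\begin{enumerate}
\item[(a)] $|\nabla_{y_j}F|\le\Lambda L^5/N$;
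\item[(b)] moving one point $z_j$ changes $F$ by at most $\Lambda/N$;
\item[(c)] moving one point $z_j$ within $\RR^6\setminus\Gamma_s$ does not change $F$.
\end{enumerate}
Then $\EE_sF$ is locally Lipschitz in $s$, and for almost every $s$ we have
\[
\Big|\frac{\dd}{\dd s}\EE_sF-\EE_s\cL F\Big|\lesssim\Lambda\,\frac{L^5}s\,N^{-1/10}.
\]
\end{lem}

\begin{proof}
A direct computation gives
\[
i\hbar\partial_s\Phi=\Big(-\frac{\hbar^2}{2s^2}\Delta-\frac\lambda{sN}\sum_{j<k}\frac1{|q_j-q_k|}\Big)\Phi .
\]
Write $u[\Theta]$ for the transform \eqref{eq:husimi} of a function $\Theta$, so that $\partial_sm=\frac2\hbar\Im(\bar u\,u[i\hbar\partial_s\Phi])$. We have
\[
u[-i\hbar\nabla_{q_j}\Phi]=(w_j-i\hbar\nabla_{y_j})u,\qquad\nabla_{w_j}m=\frac2\hbar\Im\big(\bar u\,u[q_j\Phi]\big).
\]
Define the real function $\cR$ by
\[
|q|^{-1}=V_b(y)+K_b(y)\cdot(q-y)+\cR(q,y),
\]
and let $u_{jk}$ be the integral \eqref{eq:husimi} with the additional factor $\cR(q_j-q_k,y_j-y_k)$. The above identities give
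\begin{equation}\label{eq:husimi_eq}
\cL m=-\frac\hbar{s^2}\sum_j\nabla_{y_j}\cdot\Im(\bar u\nabla_{y_j}u)-\frac{2\lambda}{sN\hbar}\sum_{j<k}\Im(\bar u\,u_{jk}).
\end{equation}
The vector field in $\cL$ is divergence free. Since $\Phi\in H^1$, the functions $w_jm$, $\bar u\nabla_{y_j}u$ and $\bar uu_{jk}$ are integrable, locally uniformly in $s$. We may therefore test \eqref{eq:husimi_eq} against $F$.

As $\|\nabla_{y_j}u\|_{L^2}=\|\nabla G\|_{L^2}\lesssim b^{-1}$, assumption (a) shows that the first sum contributes $O(\Lambda L^5s^{-2}\hbar/b)$.

For the second sum, Plancherel's theorem in $(w_1,w_2)$ gives $\int\Im(\bar uu_{12})\,\dd w_1\dd w_2=0$, because $\cR$ is real. In this term we can thus subtract from $F$ its value when $z_1$ and $z_2$ are both moved out of $\Gamma_s$. By (b) and (c), the difference is at most $\frac\Lambda N(\one_{\Gamma_s}(z_1)+\one_{\Gamma_s}(z_2))$. By symmetry, the contribution of the second sum is at most
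\begin{equation}\label{eq:remainder}
\frac{C\Lambda}{s\hbar}\int_{z_1\in\Gamma_s}|u|\,|u_{12}|\,\dd Z .
\end{equation}

Fix $z_1$ and $y_2$, and put $y=y_1-y_2$. For $|q_2-y_2|\le b$, we claim that
\begin{equation}\label{eq:taylor}
\big\|G(\cdot-y_1)\,\cR(\cdot-q_2,y)\big\|_{L^2}\lesssim\frac{b^2}{(b+|y|)^3}.
\end{equation}
Indeed, only the values $\cR(q,y)$ with $|q-y|\le2b$ enter. If $|y|\ge4b$, then \eqref{eq:taylor} follows from Taylor's formula. If $|y|<4b$, it follows from $|\cR|\le|q|^{-1}+Cb^{-1}$.

Let $\mathsf n$ be the one-particle marginal of $|\Phi|^2$. We use Plancherel's theorem in $w_2$, the isometry of the transform in $z_3,\dots,z_N$, and then \eqref{eq:pauli} at fixed $q_2$, with $n=N-1$. Since $(2\pi\hbar)^{-3}\le N-1$, we get
\[
\int|u_{12}|^2\,\dd w_2\,\dd z_3\cdots\dd z_N\lesssim\frac{b^4}{(b+|y|)^6}\,(\eta*\mathsf n)(y_2).
\]
In the same way, the corresponding integral of $|u|^2$ is at most $(\eta*\mathsf n)(y_2)$. By Cauchy--Schwarz, the integral in \eqref{eq:remainder} is then bounded by a multiple of
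\[
\int_{\Gamma_s}\int\frac{b^2\,(\eta*\mathsf n)(y_2)}{(b+|y_1-y_2|)^3}\,\dd y_2\,\dd z_1\lesssim L^3b^2\log\frac1b .
\]
The lemma follows, as $\hbar/b=b^2/\hbar=N^{-1/9}$.
\end{proof}

The last lemma is a local version of L\'evy-Leblond's bound \cite{LL} on the binding energy. The localisation by averaging over translations is as in \cite{CLY}.

\begin{lem}\label{le:binding}
For $r\ge1$, let $n_j(X)=\#\{k:|x_k-x_j|<r\}$. Then, as quadratic forms on antisymmetric functions,
\[
8U\le\|P\|^2+\frac CN\sum_j\Big(\frac{n_j}N\Big)^{4/3}+\frac Cr .
\]
\end{lem}

\begin{proof}
Let $\cB_\xi$ be the open ball of radius $r/2$ centred at $\xi$, and let $|\cB|$ be its volume. Take $\chi_\xi\in C_c^\infty(\cB_\xi)$ with $0\le\chi_\xi\le1$, $|\nabla\chi_\xi|\lesssim1/r$, and $\chi_\xi=1$ within distance $r/4$ of $\xi$. By considering the points $\xi$ with $|\xi-x|<r/8$, we see that
\begin{equation}\label{eq:slide}
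\frac1{|x-x'|}\le\frac8r+\frac{64}{|\cB|}\int\frac{\chi_\xi(x)^2\,\one_{\cB_\xi}(x')}{|x-x'|}\,\dd\xi .
\end{equation}

Let $\psi\in H^1$ be antisymmetric. Fix $\xi$ and a set $I$ of $n\ge2$ indices. The integrals below are over the region where $x_j\in\cB_\xi$ exactly for $j\in I$. Fix also $k\in I$, and freeze $x_k$ and the variables outside $I$. Then $\psi$ is antisymmetric in the remaining $n-1$ variables. After normalisation, its one-particle density matrix $\gamma$ on $L^2(\cB_\xi)$ satisfies $0\le\gamma\le1$, and so does $\chi_\xi\gamma\chi_\xi$ on $L^2(\RR^3)$.

The operator $\frac12|p|^2-\mathfrak z|x-x_k|^{-1}$ has the eigenvalues $-\mathfrak z^2/(2\hbar^2l^2)$, $l\ge1$, with multiplicity $l^2$. Its trace against $\chi_\xi\gamma\chi_\xi$ is therefore at least $-C\mathfrak z^2\hbar^{-2}n^{1/3}$. Since $\frac12|p(\chi_\xi\phi)|^2\le|p\phi|^2+Cr^{-2}|\phi|^2$, we obtain
\[
\mathfrak z\sum_{j\in I\setminus\{k\}}\int\frac{\chi_\xi(x_j)^2}{|x_j-x_k|}|\psi|^2\le\sum_{j\in I}\int|p_j\psi|^2+C\big(nr^{-2}+\mathfrak z^2\hbar^{-2}n^{1/3}\big)\int|\psi|^2 .
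\]
Choose $\mathfrak z=256\lambda n/N$ and average over $k\in I$. As $n\le n_j$ for $j\in I$, this gives
\[
\frac{256\lambda}N\sum_{j\ne k\in I}\int\frac{\chi_\xi(x_j)^2}{|x_j-x_k|}|\psi|^2\le\sum_{j\in I}\int\Big(|p_j\psi|^2+C\Big(r^{-2}+\Big(\frac{n_j}N\Big)^{4/3}\Big)|\psi|^2\Big).
\]
We sum over $I$, integrate over $\xi$, divide by $N|\cB|$, and use \eqref{eq:slide}.
\end{proof}

Since $n_j\le N$, the lemma gives $8U\le\|P\|^2+C$. We also have $\frac{\dd}{\dd s}\scal{\|X\|^2}_s^{1/2}\le\scal{\|P\|^2}_s^{1/2}$. By \eqref{eq:data} and conservation of energy, it follows that
\begin{equation}\label{eq:apriori}
\scal{\|P\|^2}_s\lesssim1,\qquad\scal{\|X\|^2}_s\lesssim s^2\qquad\text{for all }s\ge1.
\end{equation}

\section{Proof of Theorem~\ref{th:exp}}\label{sec:exp}

We use the weighted and truncated transport cost
\[
c_s(z,z')=\min\big\{L^{10}|y-y'|^2+|w-w'|^2,\,1\big\},\qquad J(s,Z)=\min_\pi\int c_s\,\dd\pi,
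\]
where $\pi$ runs over the couplings of $\mu_Z$ and $g_s$. Note that
\begin{equation}\label{eq:Jd}
d(\mu_Z,g_s)^2\le J(s,Z)\le1,\qquad J(1,Z)\le d(\mu_Z,g_1).
\end{equation}
If $z\notin\Gamma_s$, then $c_s(z,\cdot)=1$ on the support of $g_s$. Hence $J$ satisfies the assumptions of Lemma~\ref{le:liouville} with $\Lambda=2$.

\subsection{The classical estimate}

\begin{lem}\label{le:classical}
For almost every $(s,Z)$, we have $\cL J\le Cb^{-2}/s$. If moreover $Z\in\Omega_s$, then
\[
\cL J\le\frac1s\Big(\frac{10}L+\frac C{L^2}+CL^2J^{1/6}\Big)J+\frac{Cb}s .
\]
\end{lem}

\begin{proof}
Let $J$ be differentiable at $(s,Z)$, and let $\pi$ be optimal there. Move $Z$ by the flow of $\cL$ and $z'$ by \eqref{eq:char}. The transported coupling is a competitor at later times, and the cost of a pair with $c_s=1$ cannot increase. Let $\pi_0$ be the restriction of $\pi$ to $\{c_s<1\}$. Using $2L^{10}|y-y'||w-w'|\le L^5c_s$ on this set, we get
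\begin{equation}\label{eq:LJ}
\cL J\le\Big(\frac{10}{sL}+\frac{L^5}{s^2}\Big)J+\frac{2\lambda}s\int|w-w'|\,\big|K_b*\varrho_Z(y)-e_s(y')\big|\,\dd\pi_0,
\end{equation}
where $\varrho_Z=\frac1N\sum_j\delta_{y_j}$. Since $L^5/s\lesssim L^{-2}$ and $|K_b|\lesssim b^{-2}$, the first claim follows.

Now let $Z\in\Omega_s$. Let $\alpha$ and $\alpha'$ be the $y$- and $y'$-marginals of $\pi_0$, and set $\beta=\varrho_Z-\alpha$, $\beta'=\varrho_s-\alpha'$. The measures $\beta$ and $\beta'$ are non-negative, with mass at most $J$. Only points of $\Gamma_s$ contribute to $\alpha$, and $\alpha'\le\varrho_s$. Hence
\begin{equation}\label{eq:alpha}
\|\eta*\alpha\|_{L^\infty}+\|\eta*\alpha'\|_{L^\infty}\lesssim L^3,\qquad W_2^2(\eta*\alpha,\eta*\alpha')\le L^{-10}J .
\end{equation}
We split the difference of the forces as
\[
K_b*(\alpha-\alpha')(y)+K_b*(\beta-\beta')(y)+\big(\eta*\eta*e_s(y)-e_s(y')\big),
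\]
and call (I), (II) and (III) the corresponding contributions to the integral in \eqref{eq:LJ}.

By Jensen's inequality, Proposition~\ref{pr:loeper} and \eqref{eq:alpha}, we have
\[
\int|K_b*(\alpha-\alpha')|^2\,\dd\alpha\le\int|K*\eta*(\alpha-\alpha')|^2\,(\eta*\alpha)\,\dd y\lesssim L^{-4}J .
\]
Since $\int|w-w'|^2\dd\pi_0\le J$, this gives $\text{(I)}\lesssim L^{-2}J$.

Let $\nu$ be the $y$-marginal of $|w-w'|\pi_0$. Then $\nu\le\alpha$, and $\nu$ has mass at most $J^{1/2}$. By \eqref{eq:interp} and \eqref{eq:alpha},
\[
\text{(II)}\le\int|K_b|*\nu\ \dd(\beta+\beta')\le2J\,\big\||K|*\eta*\nu\big\|_{L^\infty}\lesssim L^2J^{7/6}.
\]
Finally, $e_s$ is uniformly Lipschitz, so $\text{(III)}\lesssim\int|w-w'|(|y-y'|+b)\,\dd\pi_0\lesssim L^{-5}J+b$.
\end{proof}

\subsection{Conclusion}

To handle the term $J^{7/6}$, we stop $J$ at the level $\delta=N^{-a/2}$. Let $F=\min\{J/\delta,1\}$. This function satisfies the assumptions of Lemma~\ref{le:liouville} with $\Lambda=2/\delta$, and $\cL F=\delta^{-1}\one_{\{J<\delta\}}\cL J$ almost everywhere.

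For $L\le N^{a/40}$, we have $L^2\delta^{1/6}\le L^{-4/3}$. Lemmas~\ref{le:count}, \ref{le:liouville} and~\ref{le:classical} then give
\[
\frac{\dd}{\dd s}\EE_sF\le\frac1s\Big(\frac{10}L+\frac C{L^{4/3}}\Big)\EE_sF+\frac{CL^5}{s\delta}N^{-1/10}.
\]
By \eqref{eq:data} and \eqref{eq:Jd}, we have $\EE_1F\lesssim N^{-a}/\delta$. Multiply the above inequality by $L^{-10}$, and note that $\dd s/s=\dd L$. Both $L^{-4/3}$ and $L^{-5}$ are integrable on $[1,\infty)$, and $a\le\frac1{10}$. Gr\"onwall's inequality therefore yields
\[
\EE_sJ\le\EE_sF\lesssim L^{10}N^{-a/2}\le N^{-a/4}.
\]
Theorem~\ref{th:exp} now follows from \eqref{eq:Jd}.

\section{Proof of Theorem~\ref{th:late}}\label{sec:late}

Throughout this section, we set
\[
\eps=N^{-a/16},\qquad s_0=\exp(N^{a/50}).
\]
We write $O_N(\omega)$ for a function or an operator whose norm is at most $CN^C\omega$. Such powers of $N$ are harmless: for $s\ge s_0$ and $N$ large, any given term $O_N(s^{-1/4})$ is smaller than $N^{-2}$.

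\subsection{A convex function}

Let $\cT\subset\RR^{3N}$ be the set of vectors $T$ with $T_j=\int y\,\dd\sigma_j$, where $\sigma_1,\dots,\sigma_N$ are probability measures such that $\frac1N\sum_j\sigma_j=\sigma$. This set is compact, convex and invariant under permutations, and $|T_j|\le R$ on it. For $T\in\cT$, put
\[
\cV(T)=M-\|T\|^2=\frac1N\sum_j\int|y-T_j|^2\,\dd\sigma_j\in[0,M].
\]
The coupling $\frac1N\sum_j\delta_{Y_j}\otimes\sigma_j$ shows that, for every $Y\in\RR^{3N}$,
\begin{equation}\label{eq:W2}
W_2^2(\mu_Y,\sigma)\le\|Y\|^2-2(Y,T)+M=\|Y-T\|^2+\cV(T).
\end{equation}

For $r\ge0$, we define
\begin{equation}\label{eq:h}
h(X,r)=\max_{T\in\cT}\Big((X,T)-\frac rN\sum_{j<k}|T_j-T_k|\Big).
\end{equation}
Let $\zeta(\xi,\tau)=\zeta_1(\tau)\prod_j\zeta_0(\xi_j)$, where $\zeta_0$ and $\zeta_1$ are fixed smooth probability densities supported in $\{|\xi_j|\le\frac12\}$ and $[1,2]$. For $r>0$, set
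\[
S(X,r)=\int h(X+r\xi,r\tau)\,\zeta(\xi,\tau)\,\dd\xi\,\dd\tau,\qquad T(X,r)=N\nabla_XS(X,r).
\]

\begin{lem}\label{le:convex}
The function $S$ is smooth and convex in $(X,r)$, and symmetric in the $x_j$. Moreover:
\begin{enumerate}
\item[(a)] its derivatives in $(X,r)$ of any fixed order $l\ge1$ are $O_N(r^{1-l})$;
\item[(b)] $S=h(X,0)+O_N(r)=(X,T(X,r))+O_N(r)$;
\item[(c)] $T(X,r)\in\cT$, and $T_j(X,r)=T_k(X,r)$ whenever $|x_j-x_k|<r$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $h$ is a maximum of linear functions. It is convex, symmetric, homogeneous of degree one, and Lipschitz with constant $O_N(1)$. The same is then true of $S$.

The first derivatives of $S$ are integrals of the bounded function $\nabla h(X',r')$ against the kernel
\[
r^{-3N-1}\zeta\big((X'-X)/r,\,r'/r\big),
\]
possibly multiplied by components of the argument of $\zeta$. As $\zeta$ is a product, each further derivative of this kernel costs a factor $O_N(1/r)$ in $L^1$. This proves smoothness and (a). Part (b) follows from the Lipschitz bound and from Euler's identity $S=(X,T)+r\partial_rS$.

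For (c), let $T$ be a maximiser in \eqref{eq:h}, and replace both $T_j$ and $T_k$ by their average. The new vector is still in $\cT$. The first term in \eqref{eq:h} decreases by $\frac1{2N}(x_j-x_k)\cdot(T_j-T_k)$. The penalty decreases by at least $\frac rN|T_j-T_k|$, since by the triangle inequality the pairs other than $\{j,k\}$ do not increase it. Hence $T_j=T_k$ if $|x_j-x_k|<2r$.

At a point of differentiability, $N\nabla_Xh$ is the maximiser. So $T(X,r)$ is an average of maximisers at the points $(X+r\xi,r\tau)$. If $|x_j-x_k|<r$, then at each of these points the $j$-th and $k$-th positions are less than $2r\tau$ apart. This gives (c).
\end{proof}

From now on, we take $r=s^{3/4}$. We regard $S$, $T=T(X,r)$ and $\cV=\cV(T(X,r))$ as time dependent multiplication operators.

By (c), we have $(\nabla_{x_j}-\nabla_{x_k})S=0$ on the open set $\{|x_j-x_k|<r\}$. The same is true for the derivatives of $S$, and for smooth functions of them. For any such function $\phi$, only the pairs at distance at least $r$ contribute to
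\begin{equation}\label{eq:force}
\nabla U\cdot\nabla\phi=\frac\lambda{N^2}\sum_{j<k}K(x_j-x_k)\cdot(\nabla_{x_j}-\nabla_{x_k})\phi=O_N\big(r^{-2}\|\nabla\phi\|_{L^\infty}\big).
\end{equation}
The gradient of $U$ appears below only in this combination. The commutators with $U$ can thus be computed, as forms on $H^2$, by smoothing $|x|^{-1}$ near the origin and removing the smoothing with Hardy's inequality.

Let $\DD=\partial_s+\frac i\hbar[H,\cdot\,]$ be the Heisenberg derivative, and let $\hat P=(P,\dot r)$. Then
\begin{align*}
\DD S&=\Re\,(T,P)+\dot r\,\partial_rS,\\
\DD^2S&=\cQ+\ddot r\,\partial_rS-\frac{\hbar^2}4\Delta^2S+N\nabla U\cdot\nabla S,\qquad\cQ=\sum_{\alpha,\beta}\hat P_\alpha(\partial_\alpha\partial_\beta S)\hat P_\beta .
\end{align*}
Here $\Re$ denotes the symmetric part, and $\alpha,\beta$ run over the $3N+1$ coordinates of $(X,r)$. By convexity, Lemma~\ref{le:convex}(a) and \eqref{eq:force}, we have
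\begin{equation}\label{eq:D2S}
\DD^2S=\cQ+O_N(s^{-5/4}),\qquad\cQ\ge0 .
\end{equation}
Integrating in time, first for data in $H^2$ and then by density, we obtain
\begin{equation}\label{eq:monotone}
\scal{\DD S}_s\ge\scal{\DD S}_{s'}-N^{-1}\qquad\text{for }s\ge s'\ge s_0 .
\end{equation}

\subsection{The energy barrier}

Group the indices into classes $I$ according to the value of $T_j$, and let $\mathsf m_I=|I|/N$. The measure $\frac1N\sum_{j\in I}\sigma_j$ has mass $\mathsf m_I$ and is dominated by the bounded density $\sigma$. Its second moment about any point is therefore at least a multiple of $\mathsf m_I^{5/3}$. Hence $\sum_I\mathsf m_I^{5/3}\lesssim\cV$.

By Lemma~\ref{le:convex}(c), the number $n_j$ of Lemma~\ref{le:binding} is at most the size of the class of $j$. It follows that
\[
\frac1N\sum_j\Big(\frac{n_j}N\Big)^{4/3}\le\sum_I\mathsf m_I^{7/3}\le\Big(\sum_I\mathsf m_I^{5/3}\Big)^{7/5}\lesssim\cV^{7/5}.
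\]
We have $P-T=e^{iNS/\hbar}Pe^{-iNS/\hbar}$, and multiplication by $e^{-iNS/\hbar}$ preserves antisymmetry. So Lemma~\ref{le:binding} gives
\begin{equation}\label{eq:binding}
4U\le\tfrac12\|P-T\|^2+C_2\cV^{7/5}+C/r .
\end{equation}

Fix $\kappa>0$, independent of $N$, such that $C_2\cV^{7/5}\le\frac12\cV$ when $\cV\le2\kappa$. Let $\theta$ be a fixed smooth function of $\cV$ with values in $[0,1]$, equal to $0$ for $\cV\le\kappa$ and to $1$ for $\cV\ge2\kappa$. With $C_3=C_2M^{7/5}$, we define
\begin{equation}\label{eq:A}
A=\frac2NH-2\,\DD S+M+C_3\theta^2+\frac1N .
\end{equation}
Completing the square, we find
\[
A=\|P-T\|^2+\cV-2U+C_3\theta^2+\frac1N-2\dot r\,\partial_rS .
\]
The last term is $O_N(s^{-1/4})$. Hence \eqref{eq:binding} yields
\begin{equation}\label{eq:coercive}
A\ge\tfrac12\|P-T\|^2+\tfrac12\cV+2U\ge0\qquad\text{for }s\ge s_0 .
\end{equation}
Our aim is to show that $\scal A_s\lesssim\eps$ at all late times.

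\subsection{Choice of a starting time}

Let $s\in[s_0,s_0^2]$, $Y=X/s$ and $\ell=W_1(\mu_Y,\sigma)$. Theorem~\ref{th:exp} applies in this range. With \eqref{eq:limit}, and since the measurement error in $y_j$ is at most $b$, it gives $\scal{d(\mu_Y,\sigma)}_s\lesssim\eps^2$. An optimal coupling for $d=d(\mu_Y,\sigma)$ shows that $\ell\le d+d^{1/2}(\|Y\|+R)$. By \eqref{eq:apriori}, we conclude that $\scal\ell_s\lesssim\eps$.

Let $\pi=\frac1N\sum_j\delta_{Y_j}\otimes\sigma_j$ be optimal for $\ell$, and let $T'\in\cT$ be the vector of barycentres of the $\sigma_j$. Then
\[
(Y,T')=\int y\cdot y'\,\dd\pi\ge M-R\ell,\qquad\frac1N\sum_j|Y_j-T'_j|\le\ell .
\]
The first bound gives $h(X,0)\ge s(M-R\ell)$. By Lemma~\ref{le:convex}(b), both $S/s$ and $(Y,T)$ are then at least $M-R\ell-O_N(s^{-1/4})$. The second bound now gives
\[
M-2R\ell-O_N(s^{-1/4})\le(T',T)\le\tfrac12\big(M+\|T\|^2\big)=M-\tfrac12\cV .
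\]
Taking expectations, we obtain
\begin{equation}\label{eq:start}
\scal S_s\ge s(M-C\eps),\qquad\scal\cV_s\lesssim\eps\qquad\text{for }s\in[s_0,s_0^2].
\end{equation}

By \eqref{eq:apriori}, we have $|\scal S_s|\lesssim s$ for all $s\ge s_0$. So the average of $\scal{\DD S}_s=\frac\dd{\dd s}\scal S_s$ over $[s_0,s_0^2]$ is at least $M-C\eps$. Pick a time $s_1$ in this interval at which the average is attained. Then \eqref{eq:monotone} gives
\begin{equation}\label{eq:DS}
\scal{\DD S}_s\ge M-C\eps\qquad\text{for all }s\ge s_1 .
\end{equation}
By \eqref{eq:data} and \eqref{eq:M}, we have $\frac2N\scal H_s\le M+C\eps$. Inserting both bounds in \eqref{eq:A}, we get
\begin{equation}\label{eq:A_bound}
\scal A_s\le C\eps+C_3\scal{\theta^2}_s\qquad\text{for all }s\ge s_1 .
\end{equation}
Since $\theta^2\le\cV/\kappa$, it follows from \eqref{eq:start} that $\scal A_{s_1}\lesssim\eps$.

\subsection{Absence of tunnelling}

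It remains to control the last term in \eqref{eq:A_bound}.

\begin{lem}\label{le:tunnel}
We have $\scal{\theta^2}_s\lesssim\eps$ for all $s\ge s_1$.
\end{lem}

\begin{proof}
By Hardy's inequality and the Kato--Rellich theorem, $A$ is self-adjoint on $H^2$. Moreover, the resolvent $B=(1+A)^{-1}$ maps $L^2$ to $H^2$ with norm $O_N(1)$. Let $\Pi$ be the spectral projection of $A$ onto $[0,\kappa/4]$. We show that $\theta$ almost vanishes on the range of $\Pi$, and then that the state stays close to this range.

\smallskip\noindent\emph{Step 1.} Let $A'=A+\frac\kappa2\one_{\{\cV<\kappa\}}$. Then $A'\ge\kappa/2$ by \eqref{eq:coercive}, and $A'\theta=A\theta$. Differentiating $e^{-\tau A'}\theta\,\Pi e^{\tau A\Pi}$ in $\tau$, we find
\[
\theta\,\Pi=\int_0^\infty e^{-\tau A'}[A,\theta]\,\Pi e^{\tau A\Pi}\,\dd\tau .
\]
The operators $[A,\theta]$ and $\DD\theta$ are of first order, with coefficients $O_N(r^{-1})$. The integrand therefore has norm $O_N(r^{-1})e^{-\kappa\tau/4}$. Using also $\DD(\theta^2)=\theta\,\DD\theta+(\DD\theta)\theta$, we obtain
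\begin{equation}\label{eq:forbidden}
\theta\,\Pi=O_N(r^{-1}),\qquad\Pi\,\DD(\theta^2)\,\Pi=O_N(r^{-2}).
\end{equation}

\smallskip\noindent\emph{Step 2.} Put $\cW=2\cQ-C_3\DD(\theta^2)$. Since $\DD H=0$, it follows from \eqref{eq:A} and \eqref{eq:D2S} that
\[
\DD B=-B(\DD A)B=B\cW B+O_N(s^{-5/4}).
\]
We claim that
\begin{equation}\label{eq:commutator}
[B,B\cW B]=-B^2[A,\cW]B^2=O_N(r^{-2}).
\end{equation}
Both $A+2U$ and $\cW$ are differential operators of order two. By Lemma~\ref{le:convex}(a), the derivatives of order $l\ge0$ of their coefficients are $O_N(r^{-l})$ and $O_N(r^{-1-l})$ respectively. In each term of their commutator, at least one derivative falls on a coefficient. So $[A+2U,\cW]$ has order at most three, and its coefficients and their derivatives are $O_N(r^{-2})$.

In $[U,\cW]$, the potential appears only through $\nabla U\cdot\nabla\phi$, with $\phi=\partial_\beta S$ or $\phi=\theta^2$. By \eqref{eq:force}, this commutator is a first order form with coefficients $O_N(r^{-3})$. Thus $[A,\cW]$ is a form on $H^2$ of norm $O_N(r^{-2})$, and \eqref{eq:commutator} follows.

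\smallskip\noindent\emph{Step 3.} Fix a real smooth function $\varphi$ with compact support in $((1+\kappa/4)^{-1},1)$ and $\int\varphi^2=1$. Let $\chi\in C_c^\infty(\RR)$ satisfy $\chi(x)=\int_0^x\varphi^2$ on $[0,1]$. Then
\begin{equation}\label{eq:chi}
\varphi(B)=\Pi\varphi(B),\qquad1-\Pi\le1-\chi(B)\le C(1-B)\le CA .
\end{equation}
Writing $\chi(B)=\int\hat\chi(\tau)e^{i\tau B}\dd\tau$, we have
\[
\DD\chi(B)=\int i\tau\hat\chi(\tau)\int_0^1e^{i\vartheta\tau B}(\DD B)e^{i(1-\vartheta)\tau B}\,\dd\vartheta\,\dd\tau .
\]
By \eqref{eq:commutator}, the commutator of $B\cW B$ with $e^{i\tau B}$ is $O_N(|\tau|r^{-2})$. Its commutator with $\varphi(B)$ is then $O_N(r^{-2})$. As $\chi'(B)=\varphi(B)^2$ and $r^{-2}=s^{-3/2}$, we get
\[
\DD\chi(B)=\varphi(B)B\,\cW\,B\varphi(B)+O_N(s^{-5/4}).
\]
The part of $\cW$ coming from $\cQ$ is non-negative. The other part contributes $O_N(r^{-2})$, by \eqref{eq:forbidden} and \eqref{eq:chi}. Hence $\DD\chi(B)\ge-O_N(s^{-5/4})$. Integrating from $s_1$ and using \eqref{eq:chi}, we obtain
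\[
\scal{1-\Pi}_s\le\scal{1-\chi(B)}_{s_1}+N^{-1}\lesssim\scal A_{s_1}+N^{-1}\lesssim\eps .
\]
Finally, $\scal{\theta^2}_s\le2\|\theta\,\Pi\|_{\rm op}^2+2\scal{1-\Pi}_s\lesssim\eps$ by \eqref{eq:forbidden}.
\end{proof}

\subsection{Conclusion}

Combining \eqref{eq:coercive}, \eqref{eq:A_bound} and Lemma~\ref{le:tunnel}, we have
\begin{equation}\label{eq:final}
\big\langle\|P-T\|^2+\cV+U\big\rangle_s\lesssim\eps\qquad\text{for all }s\ge s_1 .
\end{equation}
By conservation of energy, it follows that $\scal{\|P\|^2}_s\le M+C\eps$ at these times.

Now let $s\ge s_0^3$ and $Y=X/s$, so that $s_1/s\le1/s_0$. Integrating the last bound from $s_1$ and using \eqref{eq:apriori}, we get $\scal{\|Y\|^2}_s\le M+C\eps$. Integrating \eqref{eq:DS} and using Lemma~\ref{le:convex}(b), we get $\scal{(Y,T)}_s\ge M-C\eps$. By \eqref{eq:W2}, these two bounds give
\[
\big\langle W_2^2(\mu_Y,\sigma)+\|Y-T\|^2\big\rangle_s\lesssim\eps .
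\]
Since $\|P-Y\|^2\le2\|P-T\|^2+2\|Y-T\|^2$, this and \eqref{eq:final} prove Theorem~\ref{th:late}.

\section{Examples}\label{sec:examples}

We first check \eqref{eq:disp} at weak coupling. This is essentially the small data result of \cite{BD,HRV}, and we include a short proof in our setting.

\begin{prop}
For every probability density $f_0\in C_c^1(\RR^6)$, there exists $\lambda_0>0$ such that $f$ is dispersive for all $\lambda\le\lambda_0$.
\end{prop}

\begin{proof}
The function $\Xi(s)=\sup_{1\le\tau\le s}\|e_\tau\|_{C^{1,1/2}}$ is finite and continuous. By \eqref{eq:char}, the characteristic starting from $(y_1,w_1)$ satisfies
\[
y(s)=y_1+\Big(1-\frac1s\Big)w_1+\lambda\int_1^s\Big(\frac1\tau-\frac1s\Big)e_\tau(y(\tau))\,\frac{\dd\tau}\tau .
\]
The weight in this integral has total mass at most $1$. Hence there is an absolute constant $c>0$ such that, as long as $\lambda\Xi(s)\le c$, the matrix $\nabla_{y_1}y(s)-{\rm Id}$ has $C^{0,1/2}$ norm at most $\frac12$. For fixed $w_1$, the map $y_1\mapsto y(s)$ is then a diffeomorphism, and
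\[
\varrho_s(y)=\int g_1\big(y_1(y,w_1),w_1\big)\det\nabla_yy_1(y,w_1)\,\dd w_1 .
\]
So the $C^{0,1/2}$ norm and the support of $\varrho_s$ are bounded in terms of $f_0$ only. Schauder's estimate gives $\Xi(s)\le C(f_0)$. If $2\lambda C(f_0)\le c$, these bounds hold for all $s$ by continuity.
\end{proof}

\begin{prop}
For every probability density $f_0\in C_c^1(\RR^6)$ with $f_0\le(2\pi)^{-3}$, there are $N$-fermion states satisfying \eqref{eq:data} with $a=\frac1{18}$.
\end{prop}

\begin{proof}
Let $\phi_{x,v}$ be the Gaussian coherent states of width $\hbar^{1/2}$, and set
\[
\gamma=N\iint f_0(x,v)\,|\phi_{x,v}\rangle\langle\phi_{x,v}|\,\dd x\,\dd v .
\]
Then $0\le\gamma\le1$ and $\operatorname{tr}\gamma=N$. For any such $\gamma$, Lieb \cite{Lie} constructs a mixture of $N$-particle Slater determinants with one-particle density matrix $\gamma$, whose two-particle density matrix is at most $(1-{\rm Ex})\,\gamma\otimes\gamma$. Here ${\rm Ex}$ exchanges the two particles. We take this state.

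The one- and two-particle marginals of $m$ then satisfy $m^{(2)}\le\frac N{N-1}m^{(1)}\otimes m^{(1)}$. Hence $\mu_Z(O)$ has variance at most $m^{(1)}(O)/N$ for every set $O$. Computing second moments for a single coherent state gives $W_2(m^{(1)},g_1)\lesssim\hbar/b=N^{-1/9}$. Partitioning a fixed large ball into cubes of side $N^{-1/8}$, we conclude that
\[
\EE_1\,d(\mu_Z,g_1)\lesssim N^{-1/9}+N^{-1/8}+N^{3/8}N^{-1/2}\lesssim N^{-1/9}.
\]

The expectations of $\|X\|^2$ and $\|P\|^2$ agree with the second moments of $f_0$ up to $O(\hbar)$. For the energy, it remains to bound $\scal U_1$ from below. We replace $|x|^{-1}$ by the smaller function $\min\{|x|^{-1},\ell^{-1}\}$, which is $\ell^{-2}$-Lipschitz. Since $\rho_0$ is bounded, this gives
\[
\scal U_1\ge\frac\lambda2\iint\frac{\rho_0(x)\rho_0(x')}{|x-x'|}\,\dd x\,\dd x'-C\big(\ell^2+\ell^{-2}N^{-1/9}\big).
\]
The choice $\ell=N^{-1/36}$ finishes the proof.
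\end{proof}

\begin{thebibliography}{BDFGL26}\small

\bibitem[BD85]{BD} C.~Bardos and P.~Degond. Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{2} (1985).

\bibitem[BDFGL26]{BDFGL} S.~Breteaux, C.~Dietze, J.~Faupin, V.~Grasselli and J.~Lee. Propagation estimates for the many-body boson star equation. arXiv:2610.36388.

\bibitem[BPS14]{BPS} N.~Benedikter, M.~Porta and B.~Schlein. Mean-field evolution of fermionic systems. \emph{Comm. Math. Phys.} \textbf{331} (2014).

\bibitem[BPSS16]{BPSS} N.~Benedikter, M.~Porta, C.~Saffirio and B.~Schlein. From the Hartree dynamics to the Vlasov equation. \emph{Arch. Ration. Mech. Anal.} \textbf{221} (2016).

\bibitem[CK16]{CK} S.-H.~Choi and S.~Kwon. Modified scattering for the Vlasov--Poisson system. \emph{Nonlinearity} \textbf{29} (2016).

\bibitem[CLL19]{CLL1} L.~Chen, J.~Lee and M.~Liew. Combined mean-field and semiclassical limits of large fermionic systems. arXiv:1910.09892.

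\bibitem[CLL21]{CLL2} L.~Chen, J.~Lee and M.~Liew. Convergence towards the Vlasov--Poisson equation from the $N$-fermionic Schr\"odinger equation. arXiv:2104.05465.

\bibitem[CLS21]{CLS} J.~J.~Chong, L.~Lafleche and C.~Saffirio. From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials. arXiv:2103.10946.

\bibitem[CLY88]{CLY} J.~G.~Conlon, E.~H.~Lieb and H.-T.~Yau. The $N^{7/5}$ law for charged bosons. \emph{Comm. Math. Phys.} \textbf{116} (1988).

\bibitem[CS26]{CS} L.~Chen and S.~Stegm\"uller. From many-body Schr\"odinger dynamics to magnetic Vlasov equation. arXiv:2611.10583.

\bibitem[Der93]{Der} J.~Derezi\'nski. Asymptotic completeness of long-range $N$-body quantum systems. \emph{Ann. of Math.} \textbf{138} (1993).

\bibitem[DL22]{DL} C.~Dietze and J.~Lee. Uniform in time convergence to Bose--Einstein condensation for a weakly interacting Bose gas with an external potential. arXiv:2206.15279.

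\bibitem[EESY04]{EESY} A.~Elgart, L.~Erd\H{o}s, B.~Schlein and H.-T.~Yau. Nonlinear Hartree equation as the mean field limit of weakly coupled fermions. \emph{J. Math. Pures Appl.} \textbf{83} (2004).

\bibitem[FLS18]{FLS} S.~Fournais, M.~Lewin and J.~P.~Solovej. The semi-classical limit of large fermionic systems. \emph{Calc. Var. Partial Differential Equations} \textbf{57} (2018).

\bibitem[FOPW21]{FOPW} P.~Flynn, Z.~Ouyang, B.~Pausader and K.~Widmayer. Scattering map for the Vlasov--Poisson system. arXiv:2101.01390.

\bibitem[GR21]{GR} T.~Girardot and N.~Rougerie. Semiclassical limit for almost fermionic anyons. \emph{Comm. Math. Phys.} \textbf{387} (2021).

\bibitem[Gra90]{Gra} G.~M.~Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \emph{Comm. Math. Phys.} \textbf{132} (1990).

\bibitem[HH25]{HH} S.~Hadama and Y.~Hong. Semi-classical limit of quantum scattering states for the nonlinear Hartree equation. arXiv:2507.12627.

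\bibitem[HJBV11]{HJBV} T.~D.~Hocking, A.~Joulin, F.~Bach and J.-P.~Vert. Clusterpath: an algorithm for clustering using convex fusion penalties. \emph{Proc. ICML} (2011).

\bibitem[HL26]{HL} Z.~He and Z.~Lin. The mean-field limit for the three-dimensional Coulomb system with independent initial data. arXiv:2612.42283.

\bibitem[HRV11]{HRV} H.~J.~Hwang, A.~D.~Rendall and J.~J.~L.~Vel\'azquez. Optimal gradient estimates and asymptotic behaviour for the Vlasov--Poisson system with small initial data. \emph{Arch. Ration. Mech. Anal.} \textbf{200} (2011).

\bibitem[Iac22]{Iac} M.~Iacobelli. A new perspective on Wasserstein distances for kinetic problems. \emph{Arch. Ration. Mech. Anal.} \textbf{244} (2022).

\bibitem[IPWW20]{IPWW} A.~D.~Ionescu, B.~Pausader, X.~Wang and K.~Widmayer. On the asymptotic behavior of solutions to the Vlasov--Poisson system. arXiv:2005.03617.

\bibitem[IR96]{IR} R.~Illner and G.~Rein. Time decay of the solutions of the Vlasov--Poisson system in the plasma physical case. \emph{Math. Methods Appl. Sci.} \textbf{19} (1996).

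\bibitem[Lee18]{Lee} J.~Lee. On the time dependence of the rate of convergence towards Hartree dynamics for interacting bosons. arXiv:1809.05409.

\bibitem[Lie81]{Lie} E.~H.~Lieb. Variational principle for many-fermion systems. \emph{Phys. Rev. Lett.} \textbf{46} (1981).

\bibitem[LL69]{LL} J.-M.~L\'evy-Leblond. Nonsaturation of gravitational forces. \emph{J. Math. Phys.} \textbf{10} (1969).

\bibitem[Loe06]{Loe} G.~Loeper. Uniqueness of the solution to the Vlasov--Poisson system with bounded density. \emph{J. Math. Pures Appl.} \textbf{86} (2006).

\bibitem[LP91]{LPe} P.-L.~Lions and B.~Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.} \textbf{105} (1991).

\bibitem[LP93]{LPa} P.-L.~Lions and T.~Paul. Sur les mesures de Wigner. \emph{Rev. Mat. Iberoamericana} \textbf{9} (1993).

\bibitem[LS20]{LS} L.~Lafleche and C.~Saffirio. Strong semiclassical limit from Hartree and Hartree--Fock to Vlasov--Poisson equation. arXiv:2003.02926.

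\bibitem[NS81]{NS} H.~Narnhofer and G.~L.~Sewell. Vlasov hydrodynamics of a quantum mechanical model. \emph{Comm. Math. Phys.} \textbf{79} (1981).

\bibitem[Per96]{Per} B.~Perthame. Time decay, propagation of low moments and dispersive effects for kinetic equations. \emph{Comm. Partial Differential Equations} \textbf{21} (1996).

\bibitem[Pfa92]{Pfa} K.~Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations} \textbf{95} (1992).

\bibitem[PRSS17]{PRSS} M.~Porta, S.~Rademacher, C.~Saffirio and B.~Schlein. Mean field evolution of fermions with Coulomb interaction. \emph{J. Stat. Phys.} \textbf{166} (2017).

\bibitem[Smi26]{Smi} M.~Smith. The semiclassical limit from Hartree to Vlasov at positive density: strong uniform-in-time convergence and scattering. arXiv:2607.22490.

\bibitem[Spo81]{Spo} H.~Spohn. On the Vlasov hierarchy. \emph{Math. Methods Appl. Sci.} \textbf{3} (1981).

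\bibitem[ST24]{ST} V.~Schlue and M.~Taylor. Inverse modified scattering and polyhomogeneous expansions for the Vlasov--Poisson system. arXiv:2404.15885.

\bibitem[Yaf93]{Yaf} D.~Yafaev. Radiation conditions and scattering theory for $N$-particle Hamiltonians. \emph{Comm. Math. Phys.} \textbf{154} (1993).

\end{thebibliography}

\end{document}
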